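\documentclass[11pt, reqno]{amsart}

\usepackage{amsfonts, amssymb}
\usepackage{hyperref}
\usepackage{parskip}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}

\title{Finite-time blowup for the Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Zakharov system in the energy space in dimensions $2 \leq d \leq 4$.
We prove that every radial solution of negative energy blows up in finite time,
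which removes the infinite-time alternative from Merle's theorem of 1996.
For $d = 2$ any equivariance index is allowed, and for $d = 3, 4$ the result holds on the whole
unstable side of the region below the ground state. For $d = 3$ we also show that every global
radial solution is bounded in the energy space, whatever its energy, and that solutions on the
unstable side are unbounded even without symmetry.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Zakharov system models the interaction of Langmuir waves with ion-acoustic waves in a plasma.
Its unknowns are the complex envelope $u$ of the electric field, the real deviation $n$ of the ion
density from equilibrium, and the ion velocity $v$, which is a real gradient field.
With the sound speed normalized to one, the equations on $\R^{1+d}$ are
\begin{equation} \label{Z}
\begin{cases}
i \partial_t u + \Delta u = n u \\
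\partial_t n + \nabla \cdot v = 0 \\
\partial_t v + \nabla (n + |u|^2) = 0
\end{cases}
\end{equation}
Eliminating $v$ gives the wave equation $\partial_t^2 n - \Delta n = \Delta |u|^2$.
We write
\[
U = (u, n, v), \qquad \rho = |u|^2, \qquad A = \| \nabla u \|_2^2, \qquad
p = \Im(\bar u \nabla u) + n v.
\]
The flow conserves the \emph{mass} $M = \int \rho \, dx$, the \emph{momentum} $P = \int p \, dx$,
and the \emph{energy}
\begin{equation} \label{energy}
E = \int \Big[ |\nabla u|^2 + n \rho + \frac{n^2 + |v|^2}{2} \Big] dx
= A - \frac12 \| u \|_4^4 + \frac12 \| n + \rho \|_2^2 + \frac12 \| v \|_2^2.
\end{equation}
The energy space $\cH$ consists of all $U \in H^1 \times L^2 \times L^2$ with $v$ curl-free, and
\[
\| U \|^2 = M + A + \| n \|_2^2 + \| v \|_2^2.
\]
The system is locally wellposed in $\cH$ for $d \leq 4$. We denote the maximal lifespan by $(T_-, T_+)$.

Zakharov \cite{Za72} introduced \eqref{Z} in order to describe the collapse of Langmuir waves
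in finite time; see \cite{SuSu99} for the physical and numerical background.
For the focusing cubic Schr\"odinger equation, which is the subsonic limit of \eqref{Z}, collapse at negative
energy follows from the virial identity for data of finite variance \cite{Gl77} and for radial data \cite{OgTs91}.
Merle \cite{Me96} found a virial identity for \eqref{Z} and proved that in dimensions two and three
a radial solution with $E < 0$ either blows up in finite time or becomes unbounded as $t \to \infty$.
The second possibility is called \emph{growup}. It has been conjectured since then that only the first occurs.

The same alternative appears in the radial theory below the ground state, due to Guo, Nakanishi, and Wang
\cite{GuNaWa13} for $d = 3$ and to Guo and Nakanishi \cite{GuNa21} for $d = 4$.
It also appears in the recent work \cite{GuNa26} on the three-dimensional dynamics above the ground state.
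Particular solutions that blow up in finite time have been constructed by Glangetas and Merle
\cite{GlMe94} for $d = 2$ and by Krieger and Schmid \cite{KrSc24} for $d = 4$.
For $d = 3$ there are lower bounds on the rate of a hypothetical blowup \cite{CoCzSu13},
but to our knowledge no solution was known to blow up in finite time.

In this article we rule out growup in Merle's theorem, and in three dimensions we rule it out
for all radial solutions.

\begin{defin}
We call $U \in \cH$ \emph{radial} if $u$ and $n$ are radial and $v$ is a radial multiple of $x$.
When $d = 2$, we call $U$ \emph{equivariant} if $n$ and $v$ are of this form and
$u = e^{i m \theta} f(r)$ for some $m \in \Z$. When $d \geq 3$, equivariant means radial.
\end{defin}

Our first theorem is the following.

\begin{thm} \label{thm:neg}
Let $2 \leq d \leq 4$ and let $U(0) \in \cH$ be equivariant with $E < 0$.
Then $T_-$ and $T_+$ are finite. If $d \leq 3$, then $\| \nabla u(t) \|_2$ and $\| n(t) \|_2$
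tend to infinity as $t \to T_\pm$.
\end{thm}

For example, if $\varphi \in C_c^\infty$ is radial and nonzero, then the smooth data
$(\lambda \varphi, - \lambda^2 |\varphi|^2, 0)$ lead to finite-time blowup for all large $\lambda$.

For the next theorem we need the ground states.
For $d = 3$, let $Q \in H^1$ be the positive radial solution of $-\Delta Q + Q = Q^3$ and set $M_Q = \| Q \|_2^2$.
For $d = 4$, let $W = (1 + |x|^2/8)^{-1}$ and set $A_W = \| \nabla W \|_2^2$.
The unstable side of the region below the ground state is given by
\begin{align}
M E &< M_Q^2, & M A &> 3 M_Q^2 && (d = 3), \label{un3} \\
E &< \tfrac12 A_W, & A &> A_W && (d = 4). \label{un4}
\end{align}
These regions contain all data of negative energy.

\begin{thm} \label{thm:sub}
Let $U(0) \in \cH$ be radial and satisfy \eqref{un3} or \eqref{un4}. Then $T_-$ and $T_+$ are finite.
\end{thm}

On the other side, where the second inequality is reversed, radial solutions are global and scatter
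\cite{GuNaWa13, GuNa21}, and the standing waves lie on the common boundary. So Theorem \ref{thm:sub} completes a sharp dichotomy.
For $d = 3$ it applies to $(\lambda Q, - \lambda^2 Q^2, 0)$ for every $\lambda > 1$,
so the standing wave $(e^{it} Q, -Q^2, 0)$ is unstable by finite-time blowup.

Our third theorem has no restriction on the energy. It is an analogue of Cazenave's
a priori bound for the Klein--Gordon equation \cite{Ca85}.

\begin{thm} \label{thm:bdd}
Let $d = 3$ and let $U$ be a radial solution. If $T_+ = \infty$, then
\[
\limsup_{t \to \infty} \| U(t) \| \leq C(M, E) < \infty.
\]
If $T_+ < \infty$, then $\int_0^{T_+} \| \nabla u(t) \|_2^2 \, dt = \infty$.
\end{thm}

Finally, we remove the symmetry from the three-dimensional theorems of \cite{Me96, GuNaWa13} on unboundedness.

\begin{thm} \label{thm:nonrad}
Let $d = 3$ and let $U(0) \in \cH$ satisfy \eqref{un3}. Then
$\sup_{0 \leq t < T_+} \| \nabla u(t) \|_2 = \infty$.
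\end{thm}

We do not prove that $T_+ < \infty$ in Theorem \ref{thm:nonrad}, and we have no result
without symmetry for $d = 2$ or $d = 4$.

Our argument resembles the treatment of the equivariant Chern--Simons--Schr\"odinger system by Liu and Smith
\cite{LiSm16}, where a Schr\"odinger field is also coupled to a field that it generates.
They read a localized virial identity off the stress tensor of the coupled system, obtain its sign
by writing the energy as a sum of squares, and apply it to a critical element in the manner of Kenig and Merle \cite{KeMe06}.
In their setting the squares give positivity and hence scattering. Here they give negativity.

For \eqref{Z} the unlocalized virial identity is Merle's,
\[
\frac{d}{dt} \int x \cdot p \, dx = d E - (d-2) A - (d-1) \| v \|_2^2.
\]
The right side does not control $n$, whereas the functional on the left contains $\int x \cdot n v$.
This is why the identity yields growth but not blowup. We make two changes.
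First, we localize at radius $R$ with a vector field that differs from $x$ already near the origin.
The localization error then contains the square $- \int \frac{|x|^2}{R^2 + |x|^2} n^2$, which is exactly what is needed
to bound the functional. The functional therefore grows exponentially, at a rate comparable to $1/R$.
Second, we let $R$ decrease to zero at a small constant speed. The growth rate then becomes infinite
in finite time, and it outruns the errors, which are only powers of $1/R$.

Several ingredients come from earlier work. The use of the radial Sobolev inequality in a localized virial identity
is due to Ogawa and Tsutsumi \cite{OgTs91}. A radius adapted to the time remaining before blowup is used in
\cite{MeRaSz14} to bound blowup rates. The extra multiplier that we need for $d = 4$ is a local form
of one contained in the virial identity of \cite{GuNaWa13}. Nguyen and Dinh \cite{NgDi26} recently excluded
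growup for the radial mass-critical fractional Schr\"odinger equation, also through a new choice of virial field.

For Theorem \ref{thm:nonrad} we argue by concentration compactness, as Holmer and Roudenko \cite{HoRo10} did for
the cubic Schr\"odinger equation. Since \eqref{Z} has no Galilean symmetry, we take the virial identity only in
the directions orthogonal to the momentum. This device is due to Pausader \cite{Pa10}, and it was
applied to focusing scattering problems in \cite{InNi26, InKoNi26}. For the motion of critical elements of \eqref{Z}
in the four-dimensional scattering problem, see Candy and Nakanishi \cite{CaNa26}.

The article is organized as follows. In \S \ref{sec:cauchy} we recall the Cauchy theory and some variational facts.
The virial identities are derived in \S \ref{sec:virial} and used in \S \ref{sec:blowup} to prove
Theorems \ref{thm:neg} and \ref{thm:sub}. Theorem \ref{thm:bdd} is proved in \S \ref{sec:bdd} and
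Theorem \ref{thm:nonrad} in \S \ref{sec:noaps}.

\section{The Cauchy theory} \label{sec:cauchy}

We use the following results. Parts (1)--(4) are from \cite{BoCo96, GiTsVe97} for $d \leq 3$ and
from \cite{CaHeNa23} for $d = 4$. Part (5) is from \cite{MaNa09}.

\begin{thm}[Cauchy theory] \label{thm:Cauchy}
Let $2 \leq d \leq 4$. Each $U_0 \in \cH$ generates a maximal solution $U \in C((T_-, T_+); \cH)$ of \eqref{Z},
unique in the function spaces of the cited works, with the following properties.
\begin{enumerate}
\item (Continuous dependence) If $U_{0,k} \to U_0$ in $\cH$ and $J \subset (T_-, T_+)$ is compact, then the
corresponding solutions exist on $J$ for large $k$ and converge to $U$ in $C(J; \cH)$.
\item (Regularity) If $U_0 \in H^\infty$, then $U \in C((T_-, T_+); H^\infty)$.
\item (Conservation laws) $M$, $P$, and $E$ are constant.
\item (Blowup criterion) If $d \leq 3$ and $T_+ < \infty$, then $\| U(t) \| \to \infty$ as $t \to T_+$.
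\item (Weak uniqueness) If $d \leq 3$, any distributional solution in $L^\infty([0, T]; \cH)$
with data $U_0$ agrees with $U$ on $[0, T] \cap [0, T_+)$.
\end{enumerate}
\end{thm}

By uniqueness the flow preserves equivariance. By (1), (2), and mollification with a radial kernel,
every solution is a locally uniform limit of $H^\infty$ solutions with the same symmetry.
The map $U(t) \mapsto (\bar u, n, -v)(-t)$ preserves solutions and all of our hypotheses,
so we only consider positive times.Let $d \leq 3$. From \eqref{energy} and the Gagliardo--Nirenberg inequality we have
\begin{equation} \label{equiv}
\| n + \rho \|_2^2 + \| v \|_2^2 \leq 2E + \| u \|_4^4, \qquad
A \leq E + \| n \|_2 \| u \|_4^2, \qquad
\| u \|_4^2 \lesssim M^{1 - \frac d4} A^{\frac d4}.
\end{equation}
So a bound on either $A$ or $\| n \|_2$ gives a bound on $\| U \|$ in terms of $M$ and $E$.
In view of (4), the last sentence of Theorem \ref{thm:neg} follows from the one before it.

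The sharp Gagliardo--Nirenberg and Sobolev inequalities \cite{We83, Ta76} read
\begin{equation} \label{GN}
\| u \|_4^4 \leq \frac{4}{3 \sqrt 3} \frac{M^{1/2} A^{3/2}}{M_Q} \quad (d = 3), \qquad \qquad
\| u \|_4^4 \leq \frac{A^2}{A_W} \quad (d = 4).
\end{equation}

\begin{lem}[Trapping] \label{lem:trap}
The conditions \eqref{un3} and \eqref{un4} are preserved by the flow, and they hold whenever $E < 0$.
Moreover, \eqref{un3} implies that $M \| \partial_e u \|_2^2 > M_Q^2$ for every unit vector $e$.
\end{lem}

\begin{proof}
For $d = 3$ put $y = M A / M_Q^2$. By \eqref{energy} and \eqref{GN},
$M E / M_Q^2 \geq y - 2 (y/3)^{3/2}$. The right side is nonnegative on $[0, 3]$ and equals $1$ at $y = 3$.
For $d = 4$ we have $E \geq A - A^2 / (2 A_W)$, where the right side is nonnegative for $A \leq A_W$ and equals $A_W / 2$
at $A = A_W$. The first two claims follow from these facts and the continuity of $A(t)$.

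For the last claim we may take $e = e_3$. Put $a = \| \partial_3 u \|_2^2$ and $b = A - a$.
Applying \eqref{GN} to $u(x_1, x_2, \lambda x_3)$ with $\lambda^2 = b / (2a)$ gives
\[
\| u \|_4^4 \leq 2 b s, \qquad s := \sqrt{M a} / M_Q.
\]
Hence $E \geq a + b (1 - s)$. With $z = M b / M_Q^2$ we obtain $1 > s^2 + z (1 - s)$, which excludes $s = 1$.
If $s < 1$, it gives $z < 1 + s$ and so $y = s^2 + z < 3$, contrary to \eqref{un3}.
\end{proof}

\section{Virial and Morawetz identities} \label{sec:virial}

Repeated indices are summed from $1$ to $d$. The part of the stress tensor that we need is
\[
T_{jk} = 2 \Re(\partial_j \bar u \, \partial_k u) + v_j v_k
+ \delta_{jk} \Big( n \rho + \frac{n^2}{2} - \frac{|v|^2}{2} \Big).
\]

\begin{lem}[Virial identity] \label{lem:virial}
Let $X(t, x)$ be a real vector field, Lipschitz in $t$, such that $X$, $\partial_t X$, and the spatial derivatives of $X$
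up to order three are bounded. Then every solution satisfies, for almost every $t$,
\begin{equation} \label{virial}
\frac{d}{dt} \int X \cdot p \, dx
= \int \Big[ \partial_t X \cdot p + \partial_k X_j \, T_{jk} - \frac12 \rho \, \Delta (\nabla \cdot X) \Big] dx,
\end{equation}
and the function being differentiated is locally Lipschitz.
\end{lem}

\begin{proof}
For an $H^\infty$ solution, the Schr\"odinger equation gives
\[
\partial_t \Im(\bar u \partial_j u)
= -2 \partial_k \Re(\partial_j \bar u \, \partial_k u) + \frac12 \partial_j \Delta \rho - \rho \, \partial_j n.
\]
Since $v$ is curl-free, $v_j \nabla \cdot v = \partial_k (v_j v_k) - \frac12 \partial_j |v|^2$, and so
\[
\partial_t (n v_j) = - \partial_k (v_j v_k) + \frac12 \partial_j (|v|^2 - n^2) - n \, \partial_j \rho.
\]
Adding, we get $\partial_t p_j + \partial_k T_{jk} = \frac12 \partial_j \Delta \rho$, and \eqref{virial} follows
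on integrating by parts. Every term in the time-integrated identity is continuous on $\cH$, so it extends
to all solutions by approximation.
\end{proof}

For $R > 0$ we define
\[
g = \Big( 1 + \frac{|x|^2}{R^2} \Big)^{-1/2}, \qquad
w = 1 - g^2 = \frac{|x|^2}{R^2 + |x|^2}, \qquad
V(R, t) = \int g \, x \cdot p \, dx.
\]
The vector field $X = g x$ satisfies
\begin{equation} \label{X}
\partial_k X_j = g \delta_{jk} - g^3 \frac{x_j x_k}{R^2}, \qquad
|X| = R \sqrt w, \qquad |\partial_R X| = w^{3/2}.
\end{equation}
Its divergence is $d - q$, where $q = (d-1)(1 - g) + (1 - g^3)$. Because $0 < g \leq 1$ and $d \leq 4$,
\begin{equation} \label{q}
w \leq 2(1 - g) \leq d (1 - g) \leq q \leq 6 w.
\end{equation}
Below, $\partial_t V$ always denotes the derivative at fixed $R$. By \eqref{virial}, $V$ is a $C^1$ function of $(R, t)$.

\begin{lem}[Localized virial inequality] \label{lem:local}
Every solution satisfies
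\begin{equation} \label{master}
\partial_t V \leq d E - (d-2) A - \int w |\nabla u|^2 dx - \frac12 \| v \|_2^2
- \int q \Big( n \rho + \frac{n^2}{2} \Big) dx + \frac{C M}{R^2}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{X}, $\partial_k X_j \leq g \delta_{jk}$ as quadratic forms. Also $|\Delta (\nabla \cdot X)| \lesssim R^{-2}$. So
\[
\partial_t V \leq \int \Big[ 2 g |\nabla u|^2 + g |v|^2
+ (d - q) \Big( n \rho + \frac{n^2}{2} - \frac{|v|^2}{2} \Big) \Big] dx + \frac{C M}{R^2}.
\]
Subtracting $d E$, we find
\[
\partial_t V - d E \leq - \int \Big[ (d - 2g) |\nabla u|^2 + \Big( d - g - \frac q2 \Big) |v|^2
+ q \Big( n \rho + \frac{n^2}{2} \Big) \Big] dx + \frac{C M}{R^2}.
\]
Finally, $d - 2g \geq d - 2 + w$ and $d - g - \frac q2 = \frac12 (d + (d-3) g + g^3) \geq \frac12$.
\end{proof}

In four dimensions we need a second identity. There $v = \nabla \psi$ for a unique $\psi \in \dot H^1 \subset L^4$,
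and Hardy's inequality gives $\| \psi / |x| \|_2 \leq \| v \|_2$. Set
\[
L(R, t) = \int g \, n \psi \, dx.
\]

\begin{lem}[Morawetz identity] \label{lem:Mor}
Let $d = 4$. Then $R^{-1} |L| + |\partial_R L| \leq 2 \| n \|_2 \| v \|_2$, and
\begin{equation} \label{Mor}
\partial_t L = \int g \, (|v|^2 - n^2 - n \rho) \, dx - \frac12 \int \psi^2 \Delta g \, dx.
\end{equation}
The last term is $O(\| v \|_2^2)$ uniformly in $R$.
\end{lem}

\begin{proof}
The bounds follow from Hardy's inequality, since $|x| g \leq R$, $|x| |\partial_R g| \leq 1$, and $|x|^2 |\Delta g| \lesssim 1$.
For an $H^\infty$ solution we have $\partial_t \psi = -(n + \rho)$, and therefore
\[
\partial_t L = \int v \cdot \nabla (g \psi) \, dx - \int g \, n (n + \rho) \, dx.
\]
This is \eqref{Mor}, because $\psi v = \frac12 \nabla (\psi^2)$. The general case follows by approximation.
\end{proof}

The proofs of Theorems \ref{thm:neg} and \ref{thm:sub} use symmetry only through the next lemma.

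\begin{lem}[Radial bounds] \label{lem:radial}
If $u \in H^1$ and $|u|$ is radial, then
\begin{align*}
\int w \rho^2 dx &\leq R^{-1} M^{3/2} \| \sqrt w \, \nabla u \|_2 && (d = 2), \\
\int w \rho^2 dx &\leq R^{-2} M^{3/2} A^{1/2} && (d = 3), \\
\int w^2 \rho^2 dx &\leq R^{-3} M^{3/2} A^{1/2} && (d = 4).
\end{align*}
\end{lem}

\begin{proof}
Let $h \geq 0$ be a nondecreasing function of $r = |x|$. Since $|\partial_r |u|| \leq |\nabla u|$ and the unit sphere has measure at least $2$,
\[
h(r) \rho(r) \leq 2 \int_r^\infty h \, |u| \, \big| \partial_r |u| \big| \, dr'
\leq \int h \, |x|^{1-d} |u| |\nabla u| \, dx.
\]
Take $h = w$ for $d = 2, 3$ and $h = w^2$ for $d = 4$. Since $\sqrt w \leq \min(1, |x| / R)$,
the weight $h |x|^{1-d}$ is at most $\sqrt w / R$, $R^{-2}$, and $R^{-3}$ in the three cases.
Now use Cauchy--Schwarz and $\int h \rho^2 \leq M \sup (h \rho)$.
\end{proof}

\section{Finite-time blowup} \label{sec:blowup}

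\subsection{Contracting the radius}

The following lemma shows that along a global solution a localized virial functional cannot become very negative.

\begin{lem} \label{lem:contract}
Let $U \in C([0, \infty); \cH)$. Let $F \in C^1((0, \infty) \times [0, \infty))$ and
$0 \leq \cD(R, t) \leq \| U(t) \|^2$. Suppose that for some $\gamma, K > 0$ and all $R > 0$, $t \geq 0$,
\begin{align}
R^{-1} |F| + |\partial_R F| &\leq K (\cD + 1), \label{hypa} \\
\partial_t F &\leq - \gamma \cD + K (1 + R^{-6}). \label{hypb}
\end{align}
Then $F(R_0, t) \geq - C(R_0, \gamma, K)$ for all $R_0 > 0$ and $t \geq 0$.
\end{lem}

\begin{proof}
Fix $R_0$ and $t_0$, and put $\beta = \gamma / (2K)$ and $\varepsilon = \beta / 10$.
For $t_0 \leq t < t_* := t_0 + R_0 / \varepsilon$ define
\[
R(t) = R_0 - \varepsilon (t - t_0), \qquad Y(t) = - F(R(t), t).
\]
Since $\varepsilon K = \gamma / 20$, the hypotheses give
\[
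Y' = - \partial_t F + \varepsilon \partial_R F
\geq \frac{\gamma}{2} (\cD + 1) - \gamma - K (1 + R^{-6})
\geq \frac{\beta Y}{R} - \frac{K_1}{R^6},
\]
where $K_1 = (\gamma + K) R_0^6 + K$. Thus $Z = R^5 Y$ satisfies
\[
Z' \geq \frac{(\beta - 5 \varepsilon) Z - K_1}{R} = \frac{1}{R} \Big( \frac{\beta}{2} Z - K_1 \Big).
\]
Suppose that $Z(t_0) > 2 K_1 / \beta$. Then $Z$ is increasing on $[t_0, t_*)$, and by \eqref{hypa}
\[
K (\| U(t) \|^2 + 1) \geq \frac{Y(t)}{R(t)} \geq \frac{Z(t_0)}{R(t)^6} \to \infty \qquad \text{as } t \to t_*.
\]
This contradicts the continuity of $U$ at $t_*$. Hence $F(R_0, t_0) \geq - 2 K_1 / (\beta R_0^5)$.
\end{proof}

\subsection{The cases $d = 2$ and $d = 3$}

Here we take $F = V$ and
\[
\cD = \int w \, (|\nabla u|^2 + n^2) \, dx + \| v \|_2^2.
\]
By \eqref{X} and $|p| \leq |u| |\nabla u| + |n| |v|$,
\begin{equation} \label{Vbound}
R^{-1} |V|, \ |\partial_R V| \leq \int \sqrt w \, |p| \, dx \leq \frac12 (\cD + M).
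\end{equation}

\begin{prop} \label{prop:23}
Let $d \in \{2, 3\}$ and $0 < \eta < 1$. There is $K = K(M, \eta)$ such that every equivariant solution satisfies
\[
\partial_t V \leq d E - (d-2)(1 - \eta) A - \frac14 \cD + K (R^{-2} + R^{-6}).
\]
\end{prop}

\begin{proof}
By completing the square and using \eqref{q},
\[
- q \Big( n \rho + \frac{n^2}{2} \Big)
= - q \Big( \frac n2 + \rho \Big)^2 - \frac{q n^2}{4} + q \rho^2
\leq - \frac{w n^2}{4} + 6 w \rho^2.
\]
By Lemma \ref{lem:radial} and Young's inequality,
\[
6 \int w \rho^2 dx \leq \frac12 \int w |\nabla u|^2 dx + \frac{18 M^3}{R^2} \quad (d = 2), \qquad
6 \int w \rho^2 dx \leq \eta A + \frac{9 M^3}{\eta R^4} \quad (d = 3).
\]
Insert these bounds into \eqref{master} and note that $R^{-4} \leq R^{-2} + R^{-6}$.
\end{proof}

\subsection{The case $d = 4$}

Now we take $F = V + c L$, with $c > 0$ small, and
\[
\cD = A + \| n \|_2^2 + \| v \|_2^2.
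\]
Then \eqref{hypa} follows from \eqref{X} and Lemma \ref{lem:Mor}.

\begin{prop} \label{prop:4}
Let $d = 4$ and let $c > 0$ be sufficiently small. There is $K = K(M, c)$ such that every radial solution satisfies
\[
\partial_t (V + c L) \leq (4 - c) E - (2 - 3c) A - \frac c4 \cD + K (R^{-2} + R^{-6}).
\]
\end{prop}

\begin{proof}
Adding $E$ to both sides of \eqref{Mor} gives
\[
\partial_t L + E \leq A + \int \Big[ (1 - g)(n \rho + n^2) - \frac{n^2}{2} \Big] dx + C \| v \|_2^2.
\]
We add $c$ times this to \eqref{master}. For $c \leq 1$, \eqref{q} shows that $c (1 - g) \leq q / 2$ and
$0 \leq q - c (1 - g) \leq 6 w$. So for small $c$,
\[
\partial_t (V + c L) \leq (4 - c) E - (2 - c) A - \frac14 \| v \|_2^2 - \frac c2 \| n \|_2^2
+ 6 \| n \|_2 \| w \rho \|_2 + \frac{C M}{R^2}.
\]
By Lemma \ref{lem:radial},
\[
6 \| n \|_2 \| w \rho \|_2 \leq \frac c4 \| n \|_2^2 + \frac{36}{c} \frac{M^{3/2} A^{1/2}}{R^3}
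\leq \frac c4 \| n \|_2^2 + c A + \frac{C M^3}{c^3 R^6},
\]
and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:neg} and \ref{thm:sub}]
By Lemma \ref{lem:trap} we may assume that either $d = 2$ and $E < 0$, or that \eqref{un3} or \eqref{un4}
holds on the whole lifespan. The leading terms in Propositions \ref{prop:23} and \ref{prop:4} are then at most
\[
2E \quad (d = 2), \qquad
3E - 3 (1 - \eta) \frac{M_Q^2}{M} \quad (d = 3), \qquad
(4 - c) E - (2 - 3c) A_W \quad (d = 4).
\]
Each of these constants is negative once $\eta$ and $c$ are small.
So in every case there are $\delta, \gamma, K > 0$ such that \eqref{hypa} holds and
\[
\partial_t F \leq - \delta - \gamma \cD + K (R^{-2} + R^{-6}) \qquad \text{for all } R > 0.
\]
This implies \eqref{hypb} after enlarging $K$. Choose $R_0$ so large that $\partial_t F(R_0, t) \leq - \delta / 2$.
If $T_+ = \infty$, then $F(R_0, t) \to - \infty$, which contradicts Lemma \ref{lem:contract}.
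\end{proof}

\section{Absence of growup} \label{sec:bdd}

In this section $d = 3$. Lemma \ref{lem:contract} will bound the time averages of $A$ along any global radial solution.
To pass to a pointwise bound, we show that $\int A \, dt$ controls the flow.

\subsection{An endpoint estimate}

The next lemma is related to the radial $L^2_t L^\infty_x$ Strichartz estimate of \cite{GuLiNaYa18}.
Its proof uses the square function argument for maximal multipliers from \cite{Ru86}.

\begin{lem} \label{lem:endpoint}
Let $f \in L^2_t \dot H^1_x(\R \times \R^3)$ be radial in $x$, with $(i \partial_t + \Delta) f \in L^2_{t,x}$.
Then for every $\lambda > 0$,
\[
\| f \|_{L^2_t L^\infty_x}^2 \lesssim \lambda \| \nabla f \|_{L^2_{t,x}}^2
+ \lambda^{-1} \| (i \partial_t + \Delta) f \|_{L^2_{t,x}}^2.
\]
\end{lem}

\begin{proof}
By parabolic scaling we may take $\lambda = 1$. With $j(z) = z^{-1} \sin z$, Fourier inversion gives
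\[
f(t, r) = \int_0^\infty \int_\R e^{-i \tau t} j(k r) G(\tau, k) \, d\tau \, dk,
\]
and by Plancherel's theorem the right side of the desired estimate is comparable to
\[
\iint \Big( 1 + \frac{(\tau - k^2)^2}{k^2} \Big) |G|^2 \, d\tau \, dk.
\]
By density we may assume that $G$ is bounded and compactly supported in $\R \times (0, \infty)$.
We split $G$ into two pieces.

\textbf{Case 1:} $|\tau - k^2| > k^2 / 2$ on the support of $G$.
The weight is then at least $1 + k^2 / 4$. The estimate follows from $|j| \leq 1$,
Minkowski's inequality and Cauchy--Schwarz in $k$, and Plancherel's theorem in $t$.

\textbf{Case 2:} $|\tau - k^2| \leq k^2 / 2$ on the support of $G$.
Then $\tau > 0$ and $\frac12 \leq k / \sqrt \tau \leq 2$. Write $k = \sqrt \tau + \mu$ and
$G_\mu(\tau) = G(\tau, \sqrt \tau + \mu)$. Since $|\tau - k^2| \geq |\mu| k$, the weight is at least $1 + \mu^2$.
By Minkowski's inequality and Cauchy--Schwarz in $\mu$, it suffices to show, uniformly in $\mu$, that
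\begin{equation} \label{maximal}
\Big\| \sup_{r > 0} \Big| \int e^{-i \tau t} j\big( (\sqrt \tau + \mu) r \big) G_\mu(\tau) \, d\tau \Big| \Big\|_{L^2_t}
\lesssim \| G_\mu \|_2.
\end{equation}
With the multiplier $e^{-r^4 \tau^2}$ in place of $j((\sqrt \tau + \mu) r)$, this follows from the Hardy--Littlewood maximal theorem.
Let $b(r, \tau)$ be the difference of the two multipliers, and put $z = r \sqrt \tau$. On the support of $G_\mu$,
\[
|b| \lesssim \min(z^2, z^{-1}), \qquad |r \partial_r b| \lesssim \min(z^2, 1).
\]
Choose $\zeta \in C_c^\infty(0, \infty)$ with $\sum_{l \in \Z} \zeta(2^{-l} z) = 1$, and set
\[
b_l = b \, \zeta(2^{-l} z), \qquad
h_l(t, r) = \int e^{-i \tau t} b_l(r, \tau) G_\mu(\tau) \, d\tau.
\]
Since $h_l$ vanishes for small $r$, we have $\sup_r |h_l|^2 \leq 2 \int |h_l| |r \partial_r h_l| \, dr / r$.
We integrate in $t$ and use Cauchy--Schwarz and Plancherel's theorem. This gives
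\[
\| \sup_r |h_l| \|_{L^2_t}^2
\lesssim \| G_\mu \|_2^2 \, \sup_\tau \| b_l \|_{L^2(dr/r)} \, \sup_\tau \| r \partial_r b_l \|_{L^2(dr/r)}
\lesssim \min(2^{4l}, 2^{-l}) \| G_\mu \|_2^2,
\]
where $\tau$ ranges over the support of $G_\mu$. Taking square roots and summing in $l$ proves \eqref{maximal}.
\end{proof}

\subsection{A controlling norm}

Put $N(t) = 1 + (\| n(t) \|_2^2 + \| v(t) \|_2^2)^{1/2}$. In the rest of this section,
constants may depend on upper bounds for $M$ and $|E|$.

\begin{prop} \label{prop:control}
For every radial solution and all $t_1 \leq t_2$ in its lifespan,
\[
N(t_2) \leq 2 N(t_1) \exp \Big( C \int_{t_1}^{t_2} A(t) \, dt \Big).
\]
\end{prop}

\begin{proof}
By approximation we may assume that the solution lies in $H^\infty$. Let $I = [t_1, t_2]$ and define the finite quantities
\[
a^2 = \int_I A \, dt, \qquad N_I = \sup_I N, \qquad Z = \| u \|_{L^2(I; L^\infty)}.
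\]
Given $\lambda > 0$, extend $u|_I$ to a function $f$ on $\R \times \R^3$ by setting
\[
f(t) = e^{i (t - t_j) \Delta - \lambda |t - t_j| |\nabla|} u(t_j)
\]
for $t < t_1$ when $j = 1$, and for $t > t_2$ when $j = 2$. By Plancherel's theorem, these two half-lines contribute
$\| u(t_j) \|_{\dot H^{1/2}}^2$ to the right side of Lemma \ref{lem:endpoint}.
From \eqref{equiv} we have $A \lesssim N^4$, so
\[
\| u(t_j) \|_{\dot H^{1/2}}^2 \leq (M A(t_j))^{1/2} \lesssim N_I^2.
\]
On $I$ we have $(i \partial_t + \Delta) f = n u$, whose $L^2_{t,x}$ norm is at most $N_I Z$. Lemma \ref{lem:endpoint} therefore gives
\[
Z^2 \lesssim \lambda a^2 + \lambda^{-1} N_I^2 Z^2 + N_I^2.
\]
Taking $\lambda$ to be a large multiple of $N_I^2$, we conclude that $Z \lesssim (1 + a) N_I$.

The last two equations of \eqref{Z} give $\frac{d}{dt} (\| n \|_2^2 + \| v \|_2^2) = -2 \int v \cdot \nabla \rho \, dx$. Hence
\[
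N_I \leq N(t_1) + \int_I \| \nabla \rho \|_2 \, dt \leq N(t_1) + 2 a Z \leq N(t_1) + C a (1 + a) N_I.
\]
So there is $a_0 > 0$ such that $N_I \leq 2 N(t_1)$ whenever $a \leq a_0$.
A general interval is a union of at most $1 + a^2 / a_0^2$ intervals of this kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdd}]
The statement for $T_+ < \infty$ follows from Proposition \ref{prop:control}, \eqref{equiv}, and the blowup criterion.

Let $T_+ = \infty$. By \eqref{Vbound} and Proposition \ref{prop:23} with $\eta = \frac12$, the function $V$ satisfies the hypotheses of
Lemma \ref{lem:contract}. Writing $V_1(t) = V(1, t)$, we obtain $V_1 \geq -C$.
The same two estimates with $R = 1$ give
\[
V_1' + \frac12 A \leq C - \frac14 \cD \leq C' - \frac12 V_1.
\]
Dropping $A$, we see that $V_1(t) \leq 2C' + 1$ for all large $t$. Integrating the inequality now yields
\[
\int_{t-1}^{t} A(s) \, ds \lesssim 1 \qquad \text{for all large } t.
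\]
In particular there is $t_1 \in [t-1, t]$ with $A(t_1) \lesssim 1$, and $N(t_1) \lesssim 1$ by \eqref{equiv}.
Proposition \ref{prop:control} gives $N(t) \lesssim 1$, and so $\| U(t) \| \lesssim 1$.
\end{proof}

\section{Absence of almost periodic solutions} \label{sec:noaps}

We now prove Theorem \ref{thm:nonrad}. Thus $d = 3$, and no symmetry is assumed.

\begin{defin}
A bounded solution on $[0, \infty)$ is \emph{almost periodic modulo translations} if there is a Lipschitz function
$z : [0, \infty) \to \R^3$ such that
\begin{equation} \label{ap}
\lim_{R \to \infty} \, \sup_{t \geq 0} \int_{|x - z(t)| \geq R}
\big( |\nabla u|^2 + \rho + \rho^2 + n^2 + |v|^2 \big) dx = 0.
\end{equation}
\end{defin}

\subsection{Construction of a critical element}

\begin{prop} \label{prop:crit}
If Theorem \ref{thm:nonrad} fails, then there is a solution that satisfies \eqref{un3} and is almost periodic modulo translations.
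\end{prop}

Let $U^*$ be a counterexample. By \eqref{equiv} and the blowup criterion, it exists on $[0, \infty)$ and satisfies
$\| U^*(t) \| \leq B$ there for some $B$. Let $\cA$ be the set of all data in $\cH$ whose solutions exist on $[0, \infty)$ and obey the same bound.
This set is invariant under translations and under the forward flow.

\begin{lem} \label{lem:weak}
The set $\cA$ is weakly sequentially closed.
\end{lem}

\begin{proof}
Let $U_k$ be solutions with data in $\cA$ such that $U_k(0) \rightharpoonup U_0$.
By \eqref{Z}, the derivatives $\partial_t U_k$ are bounded in $L^\infty_t H^{-1}_x$. So along a subsequence $U_k(t) \rightharpoonup \tilde U(t)$ for every $t \geq 0$,
where $\tilde U$ is weakly continuous and $\| \tilde U(t) \| \leq B$.
By Rellich's theorem $u_k(t) \to \tilde u(t)$ in $L^4_{\mathrm{loc}}$, and we may pass to the limit in the nonlinear terms.
By parts (5) and (4) of Theorem \ref{thm:Cauchy}, the solution with data $U_0$ equals $\tilde U$ and exists on $[0, \infty)$.
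\end{proof}

Set $\omega = M_Q^2 / M(U^*)^2$ and $S = E + \omega M$. By \eqref{un3}, the number $\sigma := \max(S(U^*), 0)$ satisfies
\[
\delta := 2 M_Q \sqrt \omega - \sigma > 0.
\]
Define
\[
\cK = \{ U \in \cA : S \leq \sigma, \ M A > 3 M_Q^2 \}.
\]
Since $\omega M + M_Q^2 / M \geq 2 M_Q \sqrt \omega$, every element of $\cK$ satisfies
\begin{equation} \label{gap}
E \leq M_Q^2 / M - \delta,
\end{equation}
and in particular \eqref{un3}. The set $\cK$ contains $U^*(0)$, and it is invariant under the forward flow by Lemma \ref{lem:trap}.

\begin{lem} \label{lem:profile}
Every sequence $U_k \in \cK$ has a subsequence that, after translations, converges weakly to an element of $\cK$.
\end{lem}

\begin{proof}
We use the profile decomposition in $H^1$ \cite{HmKe05}. Along a subsequence there are $x_k^j \in \R^3$, $j \geq 1$, with
$|x_k^j - x_k^l| \to \infty$ for $j \neq l$, such that
\[
u_k(\cdot + x_k^j) \rightharpoonup u^j, \qquad \lim_{k \to \infty} \| u_k \|_4^4 = \sum_j \| u^j \|_4^4.
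\]
By a diagonal argument we may assume that $U_k(\cdot + x_k^j) \rightharpoonup U^j = (u^j, n^j, v^j)$ for each $j$.
Then $U^j \in \cA$ by Lemma \ref{lem:weak}, and $\rho_k(\cdot + x_k^j) \rightharpoonup |u^j|^2$ in $L^2$.
Because the centers diverge from one another, the lower limit of each of
$\| u_k \|_2^2$, $\| \nabla u_k \|_2^2$, $\| n_k + \rho_k \|_2^2$, and $\| v_k \|_2^2$ is at least the sum of the corresponding
quantities for the profiles. With $H = A - \frac34 \| u \|_4^4$, this and \eqref{energy} give
\[
\sum_j S(U^j) \leq \sigma, \qquad \sum_j H(u^j) \leq \liminf_{k \to \infty} H(u_k).
\]
On $\cK$ we have $H \leq \frac12 (3E - A) \leq - \frac32 \delta$, by \eqref{energy} and \eqref{gap}.

If some $S(U^j)$ is negative, then $E(U^j) < 0$, and $U^j \in \cK$ by Lemma \ref{lem:trap}.
Otherwise $S(U^j) \leq \sigma$ for all $j$, and we choose $j$ with $H(u^j) < 0$.
By \eqref{GN}, $H \geq A \big( 1 - \sqrt{M A / (3 M_Q^2)} \big)$. So this profile has $M A > 3 M_Q^2$ and belongs to $\cK$.
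\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
By Lemma \ref{lem:profile} and weak lower semicontinuity, $M$ attains its minimum on $\cK$. Let $\cK_*$ be the set of minimizers.
Suppose that $U_k \in \cK_*$ and $U_k \rightharpoonup U \in \cK$. Minimality forces $U \in \cK_*$ and $u_k \to u$ in $L^2$, hence also in $L^4$. Therefore
\begin{equation} \label{defect}
E(U_k) = E(U) + \| \nabla (u_k - u) \|_2^2 + \frac12 \| n_k - n \|_2^2 + \frac12 \| v_k - v \|_2^2 + o(1).
\end{equation}
It follows from Lemma \ref{lem:profile} and \eqref{defect} that $E$ attains its minimum on $\cK_*$.

Let $U(t)$ be the solution issuing from such a minimizer. Each $U(t)$ with $t \geq 0$ is again a minimizer.
So Lemma \ref{lem:profile} and \eqref{defect} show that every sequence $U(t_k)$ has a subsequence that converges
strongly in $\cH$ after translations. Consequently, for each $\eta > 0$ there is a radius $r(\eta)$ such that at every time the integrand
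in \eqref{ap} has integral at most $\eta$ outside some ball of radius $r(\eta)$.

Let $y(t)$ be the center of this ball for $\eta = M/4$, and put $r_0 = r(M/4)$. For smaller $\eta$ the corresponding ball meets $B(y(t), r_0)$,
as each of them carries more than half of the mass. Thus \eqref{ap} holds with $y$ in place of $z$.
Next, $\partial_t \rho = -2 \nabla \cdot \Im(\bar u \nabla u)$ gives
\[
\Big| \frac{d}{dt} \int \phi \rho \, dx \Big| \leq B^2 \| \nabla \phi \|_\infty
\]
for Lipschitz $\phi$ of compact support. Take $0 \leq \phi \leq 1$ equal to one on $B(y(t), r_0)$ and to zero outside $B(y(t), r_0 + D)$,
with $|\nabla \phi| \leq 1/D$ and $D = 8 B^2 / M$. For $|t' - t| \leq 1$, the larger ball then carries more than half of the mass at time $t'$.
Hence $|y(t') - y(t)| \leq 2 r_0 + D$. We may therefore take $z$ to be the piecewise linear function that agrees with $y$ at the integers.
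\end{proof}

\subsection{Ruling out the critical element}

The following proposition, together with Proposition \ref{prop:crit}, proves Theorem \ref{thm:nonrad}.

\begin{prop}
No solution satisfying \eqref{un3} is almost periodic modulo translations.
\end{prop}

\begin{proof}
Suppose that $U$ is such a solution. Choose coordinates in which the conserved momentum has $P_1 = P_2 = 0$,
and write $y^\perp = (y_1, y_2, 0)$ for $y \in \R^3$. Let $\chi \in C_c^\infty(\R^3)$ equal one on the unit ball, and put
\[
X(t, x) = \chi \Big( \frac{x - z(t)}{R} \Big) (x - z(t))^\perp, \qquad J(t) = \int X \cdot p \, dx.
\]
For each $R$ the function $J$ is bounded on $[0, \infty)$.

The derivatives $\nabla X$ and $\partial_t X$ are bounded uniformly in $R$, and $\nabla^3 X = O(R^{-2})$.
On the ball $|x - z(t)| \leq R$ we have $X = (x - z(t))^\perp$ and $\partial_t X = - \dot z^\perp$.
So \eqref{virial} and \eqref{ap} give
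\[
J'(t) = - \dot z^\perp \cdot P + \int (T_{11} + T_{22}) \, dx + o(1) \qquad \text{as } R \to \infty,
\]
uniformly for almost every $t$. The first term vanishes. For the second, \eqref{energy} and Lemma \ref{lem:trap} yield
\[
\int (T_{11} + T_{22}) \, dx
= 2E - 2 \| \partial_3 u \|_2^2 - \| v^\perp \|_2^2 - 2 \| v_3 \|_2^2
\leq 2 \Big( E - \frac{M_Q^2}{M} \Big).
\]
The right side is a negative constant by \eqref{un3}. For large $R$ it follows that $J(t) \to - \infty$, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BoCo96} J. Bourgain and J. Colliander,
\emph{On wellposedness of the Zakharov system},
Internat. Math. Res. Notices (1996), no. 11, 515--546.

\bibitem{CaHeNa23} T. Candy, S. Herr, and K. Nakanishi,
\emph{The Zakharov system in dimension $d \geq 4$},
J. Eur. Math. Soc. \textbf{25} (2023), 3177--3228.

\bibitem{CaNa26} T. Candy and K. Nakanishi,
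\emph{Scattering for the 4D Zakharov system below the ground state},
arXiv:2606.19634.

\bibitem{Ca85} T. Cazenave,
\emph{Uniform estimates for solutions of nonlinear Klein--Gordon equations},
J. Funct. Anal. \textbf{60} (1985), 36--55.

\bibitem{CoCzSu13} J. Colliander, M. Czubak, and C. Sulem,
\emph{Lower bound for the rate of blow-up of singular solutions of the Zakharov system in $\R^3$},
J. Hyperbolic Differ. Equ. \textbf{10} (2013), 523--536.

\bibitem{GiTsVe97} J. Ginibre, Y. Tsutsumi, and G. Velo,
\emph{On the Cauchy problem for the Zakharov system},
J. Funct. Anal. \textbf{151} (1997), 384--436.

\bibitem{GlMe94} L. Glangetas and F. Merle,
\emph{Existence of self-similar blow-up solutions for Zakharov equation in dimension two. I},
Comm. Math. Phys. \textbf{160} (1994), 173--215.

\bibitem{Gl77} R. T. Glassey,
\emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations},
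J. Math. Phys. \textbf{18} (1977), 1794--1797.

\bibitem{GuLiNaYa18} Z. Guo, J. Li, K. Nakanishi, and L. Yan,
\emph{On the boundary Strichartz estimates for wave and Schr\"odinger equations},
J. Differential Equations \textbf{265} (2018), 5656--5675.

\bibitem{GuNa21} Z. Guo and K. Nakanishi,
\emph{The Zakharov system in 4D radial energy space below the ground state},
Amer. J. Math. \textbf{143} (2021), 1527--1600.

\bibitem{GuNa26} Z. Guo and K. Nakanishi,
\emph{Global dynamics above the ground state energy for the 3D Zakharov system},
arXiv:2608.14993.

\bibitem{GuNaWa13} Z. Guo, K. Nakanishi, and S. Wang,
\emph{Global dynamics below the ground state energy for the Zakharov system in the 3D radial case},
Adv. Math. \textbf{238} (2013), 412--441.

\bibitem{HmKe05} T. Hmidi and S. Keraani,
\emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited},
Int. Math. Res. Not. (2005), no. 46, 2815--2828.

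\bibitem{HoRo10} J. Holmer and S. Roudenko,
\emph{Divergence of infinite-variance nonradial solutions to the 3D NLS equation},
Comm. Partial Differential Equations \textbf{35} (2010), 878--905.

\bibitem{InKoNi26} T. Inui, K. Komada, and K. Nishimura,
\emph{Scattering of non-radial solutions for the fourth-order Schr\"odinger equation with $\dot H^{1/2}$-critical and supercritical nonlinearity},
arXiv:2610.05802.

\bibitem{InNi26} T. Inui and K. Nishimura,
\emph{Scattering for the quadratic NLS system in $\R^5$ without mass resonance or radial symmetry},
arXiv:2609.32364.

\bibitem{KeMe06} C. E. Kenig and F. Merle,
\emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case},
Invent. Math. \textbf{166} (2006), 645--675.

\bibitem{KrSc24} J. Krieger and T. Schmid,
\emph{Finite time blow up for the energy critical Zakharov system I: approximate solutions; II: exact solutions},
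preprints, 2024.

\bibitem{LiSm16} B. Liu and P. Smith,
\emph{Global wellposedness of the equivariant Chern--Simons--Schr\"odinger equation},
Rev. Mat. Iberoam. \textbf{32} (2016), 751--794.

\bibitem{MaNa09} N. Masmoudi and K. Nakanishi,
\emph{Uniqueness of solutions for Zakharov systems},
Funkcial. Ekvac. \textbf{52} (2009), 233--253.

\bibitem{Me96} F. Merle,
\emph{Blow-up results of virial type for Zakharov equations},
Comm. Math. Phys. \textbf{175} (1996), 433--455.

\bibitem{MeRaSz14} F. Merle, P. Rapha\"el, and J. Szeftel,
\emph{On collapsing ring blow-up solutions to the mass supercritical nonlinear Schr\"odinger equation},
Duke Math. J. \textbf{163} (2014), 369--431.

\bibitem{NgDi26} N. U. C. Nguyen and V. D. Dinh,
\emph{Finite-time blow-up for the radial mass-critical fractional nonlinear Schr\"odinger equation},
arXiv:2611.22003.

\bibitem{OgTs91} T. Ogawa and Y. Tsutsumi,
\emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation},
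J. Differential Equations \textbf{92} (1991), 317--330.

\bibitem{Pa10} B. Pausader,
\emph{Scattering for the defocusing beam equation in low dimensions},
Indiana Univ. Math. J. \textbf{59} (2010), 791--822.

\bibitem{Ru86} J. L. Rubio de Francia,
\emph{Maximal functions and Fourier transforms},
Duke Math. J. \textbf{53} (1986), 395--404.

\bibitem{SuSu99} C. Sulem and P.-L. Sulem,
\emph{The nonlinear Schr\"odinger equation: self-focusing and wave collapse},
Applied Mathematical Sciences, vol. 139, Springer, 1999.

\bibitem{Ta76} G. Talenti,
\emph{Best constant in Sobolev inequality},
Ann. Mat. Pura Appl. \textbf{110} (1976), 353--372.

\bibitem{We83} M. I. Weinstein,
\emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates},
Comm. Math. Phys. \textbf{87} (1983), 567--576.

\bibitem{Za72} V. E. Zakharov,
\emph{Collapse of Langmuir waves},
Soviet Phys. JETP \textbf{35} (1972), 908--914.

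\end{thebibliography}

\end{document}
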